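\documentclass[twoside,12pt,leqno]{article}
\usepackage{amsthm,amssymb,amsmath,hyperref}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Hb}{\overline{H}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theo}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\title{The embedding dimension of closed manifolds: the embedding conjecture up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

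\begin{document}
\maketitle

\begin{abstract}
Let $\Emb(n)$ be the least dimension of a Euclidean space in which every closed smooth $n$-manifold embeds, and let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Characteristic classes give $\Emb(n)\geq2n-\alpha(n)+1$, and the embedding conjecture predicts equality. We prove that $\Emb(n)\leq2n-\alpha(n)+10$ for every $n$ divisible by four. In the other dimensions the error is controlled by the last digits of $n$, and it is bounded outside a set of arbitrarily small density. The proof uses real algebraic varieties to filter Haefliger's obstruction, and shows that each binary digit moves the obstruction one step down this filtration.
\end{abstract}

\medskip
\noindent{\it 2020 Mathematics Subject Classification}: 57R40, 55T15, 55P91, 14F42.

\noindent{\it Keywords and phrases:} Euclidean embedding problem, binary expansion, stable Euler class, Real bordism, motivic homotopy theory.

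\tableofcontents

\section{Introduction and motivation}

Whitney proved in 1944 that every closed smooth $n$-manifold embeds in $\R^{2n}$~\cite{Wh}. Massey's relations among Stiefel--Whitney classes~\cite{Ma} later suggested that the possible improvement is governed by $\alpha(n)$, the number of ones in the binary expansion of $n$. For immersions this was confirmed by Cohen~\cite{Co}: every closed $n$-manifold with $n>1$ immerses in $\R^{2n-\alpha(n)}$. The corresponding prediction for embeddings is known as the embedding conjecture. If $\Emb(n)$ denotes the least $c$ such that every closed smooth $n$-manifold embeds smoothly in $\R^c$, it reads
\begin{equation}\label{conj}
\Emb(n)=2n-\alpha(n)+1.
\end{equation}
The right-hand side is a lower bound, because the product of the spaces $\R P^{2^i}$, taken over the binary digits $2^i$ of $n$, has $\overline w_{n-\alpha(n)}\neq0$. Brown~\cite{Br} proved the conjecture up to cobordism. For the manifolds themselves, the best general upper bound in the literature appears to be $2n-1$, valid when $n$ is not a power of two~\cite{HH,Ma}. The bound $2n-2$ is known under additional hypotheses~\cite{Tho}. See~\cite{Co2} for a survey.

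\medskip
Our starting point is the work of Cadavid-Aguilar, Gonz\'alez and Guzm\'an-S\'aenz~\cite{CGG}. They approach optimal Euclidean immersions through the higher topological complexity of projective spaces, and measure the gap between a homological lower bound and a homotopical upper bound. There the binary digits enter through the lower bound, while the upper bound comes from dimension alone. The embedding problem has the same asymmetry. In this paper we make the digits act on the upper bound, for all closed manifolds at once. Theorem~\ref{main} gives
\begin{equation}\label{four}
2n-\alpha(n)+1\;\leq\;\Emb(n)\;\leq\;2n-\alpha(n)+10\qquad\text{for all $n\equiv0\bmod4$.}
\end{equation}
For arbitrary $n$, with $\nu$ denoting the $2$-adic valuation, Corollary~\ref{all} gives
\begin{equation}\label{general}
0\;\leq\;\Emb(n)-\bigl(2n-\alpha(n)+1\bigr)\;\leq\;\nu\bigl(4\lceil n/4\rceil\bigr)+14.
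\end{equation}
In particular $2n-\Emb(n)\sim\frac12\log_2n$ on a set of density one. No assumption is made on orientability or on the fundamental group, and Cohen's theorem is not used. We do not prove the exact equality~(\ref{conj}).

\medskip
By Haefliger's theorem, the problem is to show that a stable Euler class vanishes. We first map this class into a tower whose layers are suspensions of Real bordism and whose terms are increasingly connected. The normal bundle of $M\times M$ has no Real orientation, so the tower has to be built by descent from a variety of Lagrangian subspaces. Each step of the descent costs one level in the tower, but gains one unit of Adams filtration. We then show that each binary digit raises the sum of the level and the Adams filtration by one, until the class vanishes for reasons of dimension.

\medskip
Several ideas come from earlier work. Proving that an obstruction vanishes by raising its Adams filtration goes back to Stolz~\cite{St}; see also~\cite{BHS}. Lemma~\ref{bars} is a form of the Hu--Kriz calculation of Real bordism~\cite{HK}, a theory that Kitchloo and Wilson~\cite{KW} applied to nonimmersions. Cohomological relations on powers of the Euler class of a real variety were studied by Benoist and Wittenberg~\cite{BW}. Our tower is a weight filtration in the sense of Bondarko~\cite{Bo}, and the bound on its cells resembles results of Boardman--Johnson--Wilson~\cite{BJW} and Sechin~\cite{Se}. The descent is modelled on the \v Cech constructions for quadratic forms in~\cite{Vo,SV}.

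\medskip
Section~\ref{prelim} sets up the obstruction, Section~\ref{motivic} constructs the tower, and Section~\ref{binary} treats the digits. The proof is completed in Section~\ref{final}.

\section{Preliminaries}\label{prelim}

Let $\sigma$ be the sign representation of $C_2$ and put $\rho=1+\sigma$. A \emph{$C_2$-spectrum} is a spectrum with an action of $C_2$, unless we call it genuine. Connectivity always refers to the underlying spectrum, and $k$-connective means that $\pi_i=0$ for $i<k$. The dimension $n$ is fixed throughout. For a $C_2$-spectrum $Y$ and an integer $c$, set
$$Y(c)=(S^{c\sigma-n\rho}\wedge Y)_{hC_2}.$$
If $Y$ is $k$-connective, then $\pi_0Y(c)=0$ for $2n-c<k$. The inclusion $a\colon S^0\to S^\sigma$ induces maps $a\colon Y(c)\to Y(c+1)$. It becomes null when $2$ is inverted, so every multiple of $a$ is $2$-power torsion.

\medskip
For a space $K$ with a virtual bundle $\theta$ of rank zero, let $X_K$ be the Thom spectrum of $\theta\times\theta$ over the pair $(K\times K,\text{diagonal})$. It is a connective $C_2$-spectrum under interchange of factors. Let $M$ be a closed smooth $n$-manifold, take $\theta=n-TM$, and write $X=X_M$.

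Remove an open invariant tubular neighborhood of the diagonal from $M\times M$, and let $W$ be the quotient by $C_2$. It is a compact $2n$-manifold with a line bundle $\lambda$ associated to $\sigma$. Atiyah duality identifies $\pi^0(W^{-c\lambda})$ with $\pi_0X(c)$. Let $x_c\in\pi_0X(c)$ correspond to the stable cohomotopy Euler class of $c\lambda$. Then $x_{c+1}=ax_c$.

\begin{proposition}\label{haef}
If $x_c=0$ and $2c\geq3(n+1)$, then $M$ embeds smoothly in $\R^c$.
\end{proposition}
\begin{proof}
Since $\dim W<2(c-1)$, the stable Euler class is the only obstruction to a nowhere zero section of $c\lambda$~\cite[Part~II, \S4]{CJ}. Such a section gives an equivariant map from the complement of the diagonal to $S^{c-1}$. By~\cite{Ha}, this implies the existence of an embedding when $2c\geq3(n+1)$.
\end{proof}

Let $\Sph$ be the sphere spectrum, $H=H\F$, and $\Hb$ the fiber of $\Sph\to H$. The smash powers $\Hb^j$ form the canonical Adams tower. We read $\Hb^j/\Hb^R$ as zero for $j\geq R$.

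\begin{definition}\label{pure}
A \emph{pure tower} is a sequence $\cdots\to Y_{f+1}\to Y_f\to\cdots$ of genuine $C_2$-spectra, zero for $f\gg0$ and constant with value $Y$ for $f\ll0$, in which each $G_f=Y_f/Y_{f+1}$ is a wedge of spectra
$$\Sigma^{d\rho-f}MU_\R\quad\text{with}\quad d\geq f-1.$$
For $R\geq1$ and an upward closed set $\Omega\subset\Z\times\Z_{\geq0}$, we put
$$Y_R[\Omega]=\hocolim_{(f,j)\in\Omega}\;Y_f\wedge\Hb^j/\Hb^R.$$
\end{definition}

In a pure tower, $Y_f$ is $(f-2)$-connective. The spectrum $Y_R[\Omega]$ maps to $Y\wedge\Sph/\Hb^R$. It is built from the pieces $G_f\wedge H\wedge\Hb^j$ with $(f,j)\in\Omega$ and $j<R$.

\section{Motivic input}\label{motivic}

Our main result is the following. It contains~(\ref{four}), since $\alpha(n+2)=\alpha(n)+1$ when $4$ divides $n$.

\begin{theo}\label{main}
For even $n$, every closed smooth $n$-manifold embeds smoothly in $\R^{2n-\alpha(n+2)+11}$.
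\end{theo}

The proof is given in Section~\ref{final}. In this section we move the classes $x_c$ into a pure tower. We let $T$ denote a $C_2$-spectrum whose homotopy groups are finite $2$-groups, almost all zero. Such a spectrum has a finite filtration with quotients $\Sigma^iH$.

\begin{theo}\label{approx}
Let $R\geq1$ and $\delta\geq2\sqrt n$ be integers, put $c=\delta R+1$, and let $X\to T$ be a map. There are a pure tower, a map $Y\to T$, and a class in
$$\pi_0\,Y_R[f+j\geq-1](c)$$
which has the same image as $x_c$ in $\pi_0(T\wedge\Sph/\Hb^R)(c)$.
\end{theo}

We use the stable motivic category over $\R$ and its realization functor $\Rea$, given by complex points with conjugation~\cite[\S4]{HO}. It sends $S^{2d-f,d}$ to $S^{d\rho-f}$ and $\MGL$ to $MU_\R$. Let $\Rea_*$ be the right adjoint of realization into spectra with $C_2$-action, and let $\mathcal H$ represent mod~$2$ motivic cohomology. We need the following known results, in which $Z$ is a smooth real variety.

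\begin{enumerate}
\item[(A)] The motivic sphere has $\pi_{p,q}=0$ for $p<q$, and $\bigoplus_q\pi_{q,q}$ is the Milnor--Witt $K$-theory of $\R$~\cite{Mo}.
\item[(B)] $\MGL^{p,q}(Z)=0$ for $p>2q$. Also, $\MGL\wedge\MGL$ is a free $\MGL$-module on the unit and generators of bidegrees $(2d,d)$ with $d\geq1$~\cite{Ho}.
\item[(C)] Realization $\mathcal H^{p,q}(Z)\to H^p(Z(\C)_{hC_2};\F)$ is bijective for $p\leq q$ and injective for $p=q+1$. This is the Beilinson--Lichtenbaum theorem~\cite{Vo}; see~\cite[\S4]{HO}. Further, $\pi_{**}\mathcal H=\F[\varrho,\tau]$ with $\varrho\in\pi_{-1,-1}$ and $\tau\in\pi_{0,-1}$.
\item[(D)] If $(B,I)$ is a henselian pair, then $B$ and $B/I$ have the same \'etale cohomology with finite coefficients~\cite{Ga}.
\item[(E)] Let $\Gamma=\bigcup_mO_m(\C)$ with the discrete topology. The map $B\Gamma\to BO$ is an isomorphism in mod~$2$ homology~\cite{Ka}.
\end{enumerate}

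By (C), $\Rea_*H\simeq\mathcal H[\tau^{-1}]$, and
\begin{equation}\label{BL}
(\mathcal H/\tau)^{p,q}(Z)=0\quad\text{for $p<q$.}
\end{equation}
Say that a motivic spectrum has \emph{level at most $e$} if it has a finite filtration with quotients $\Sigma^{i-2m,-m}\Th(E)$, where $0\leq i\leq e$ and $E$ is a vector bundle of rank $m$ on a smooth real variety. Such a spectrum is compact.

\begin{lemma}\label{cells}
If $\mathcal Y$ has finite level, then any map $\Rea\mathcal Y\to T$ factors through the realization of a map $\mathcal Y\to\mathcal F$, where $\mathcal F$ is a finite complex with cells $S^{p,q}$ satisfying $p-q\geq-1$.
\end{lemma}
\begin{proof}
By (A), the spheres $S^{q,q}$ generate a $t$-structure on cellular motivic spectra whose heart is the category of graded modules over the Milnor--Witt $K$-theory of $\R$. The $w$-th homotopy object is $\bigoplus_q\pi_{w+q,q}$. The spectrum $\mathcal H/\tau$ lies in the heart, where it corresponds to $\F[\varrho]$.

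The spectrum $\mathcal T=\Rea_*T$ is a finite extension of suspensions of $\mathcal H[\tau^{-1}]$. Hence it is cellular, and each of its homotopy objects has a finite filtration whose quotients are $\F[\varrho]$-modules. Every graded $\F[\varrho]$-module has a free resolution of length one. Therefore $\tau_{\leq-2}\mathcal T$ is a sequential colimit of finite extensions of wedges of spectra $\Sigma^{w+q,q}\mathcal H/\tau$ with $w\leq-1$. Compactness, the Thom isomorphism and~(\ref{BL}) give $[\mathcal Y,\tau_{\leq-2}\mathcal T]=0$.

So the adjoint $\mathcal Y\to\mathcal T$ lifts to $\tau_{\geq-1}\mathcal T$, which is built from cells with $p-q\geq-1$. By compactness the lift factors through a finite subcomplex.
\end{proof}

\begin{lemma}\label{weights}
Let $\mathcal Y_0\to\cdots\to\mathcal Y_{R-1}$ be a sequence in which $\mathcal Y_j$ has level at most $j+1$. For any map $\Rea\mathcal Y_{R-1}\to T$ there are a pure tower, a map of sequences $\Rea\mathcal Y_j\to Y_{-j-1}$, and a map $Y\to T$ through which the given map factors.
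\end{lemma}
\begin{proof}
Take $\mathcal Y_{R-1}\to\mathcal F$ from Lemma~\ref{cells}, and let $\mathcal J$ be the fiber of the unit of $\MGL$. Since $\Rea\mathcal J$ is $1$-connective and $T$ is bounded above, the map $\Rea\mathcal F\to T$ extends over the realization of $\mathcal W=\mathcal F\wedge\Sph/\mathcal J^s$ for large $s$.

Let $\mathcal P_f$ be the class of wedges of spectra $\Sigma^{2d-f,d}\MGL$. By (B), $\MGL\wedge\mathcal J^i$ belongs to $\mathcal P_i$, with all $d\geq i$. Thus $\mathcal W$ has a finite filtration in which each quotient belongs to some $\mathcal P_f$, with all $d\geq f-1$. Again by (B), all maps from $\mathcal P_f$ to $\mathcal P_{f'}$ are null when $f>f'$. So an extension with subobject in $\mathcal P_{f'}$ and quotient in $\mathcal P_f$ splits when $f\geq f'$. By interchanging and merging adjacent quotients we obtain a finite filtration $\{\mathcal W_f\}$ of $\mathcal W$ with $\mathcal W_f/\mathcal W_{f+1}\in\mathcal P_f$. Its realization is a pure tower.

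By (B) and the Thom isomorphism, all maps from $\mathcal Y_j$ to $\mathcal P_f$ are null for $f\leq-j-2$. Hence $\mathcal Y_{R-1}\to\mathcal W$ lifts to $\mathcal W_{-R}$. The restriction of this lift to $\mathcal Y_{R-2}$ lifts to $\mathcal W_{-R+1}$, and so on.
\end{proof}

The next lemma supplies the Adams filtration. For a Euclidean bundle $E$ of rank $m$ over $K$, let $Q\to K\times K$ be the bundle of isometries $\varphi\colon E_p\to E_{p'}$, with the involution $\varphi\mapsto\varphi^{-1}$. We regard $Q_+$ and $S^\sigma$ as spectra parametrized by $(K\times K)_{hC_2}$.

\begin{lemma}\label{section}
If $\delta\geq2\sqrt n$, then over the $2n$-skeleton of $(K\times K)_{hC_2}$ the map $a^\delta\colon S^{-\delta\sigma}\to H$ lifts through $H\wedge Q_+\to H$.
\end{lemma}
\begin{proof}
We may take $K=BO(m)$. Then $Q\to K\times K$ is equivalent to the diagonal, with fiber $O(m)$. Let $\mathcal O$ be the fiberwise function spectrum $F(Q_+,H)$. By duality, it suffices to find an $H$-linear map $\mathcal O\to S^{\delta\sigma}\wedge H$ over the skeleton whose restriction along the unit is $a^\delta$.

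For $1\leq i\leq m$, let $e_i\in H^i((K\times K)_{hC_2})$ be the transfer of $w_i\times1$, and let $Z_i$ be the cofiber of $e_i\colon\Sigma^{-i}H\to H$. On the diagonal, $e_i$ is the transfer of a restriction, so it vanishes. The unit of $\mathcal O$ therefore extends over $Z_i$. The product map
$$Z=Z_1\wedge_H\cdots\wedge_HZ_m\longrightarrow\mathcal O$$
is an equivalence, because the cohomology suspensions of the $w_i$ are a simple system of generators of $H^*(O(m))$.

Filter $Z$ by the product of the filtrations $H\to Z_i$. As $e_i$ factors through the transfer $C_{2+}\wedge H\to H$, there is a map $Z_i\to S^\sigma\wedge H$ under $H$. So the $\delta$-th stage of $Z$ maps to $B\wedge H$, where $B$ is the $\delta$-th stage of $S^{m\sigma}$ for the product of the filtrations $S^0\subset S^\sigma$. The complex $B$ is obtained from $S^0$ by attaching free cells of dimension at most $\delta$. Hence $a^\delta\colon S^0\to S^{\delta\sigma}$ extends over $B$. This gives the required map on the $\delta$-th stage of $Z$.

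The remaining cells of $Z$ have the form $\Sigma^{-r}H$ with $r\geq0+1+\cdots+\delta\geq2n$. The obstructions to extending over them lie in cohomological degrees $r+\delta+1>2n$, and so vanish on the skeleton.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
\emph{Step 1: a flat bundle.} The homotopy fiber of $B\Gamma\to BO$ is mod~$2$ acyclic, by (E) and because $\pi_1BO$ is a $2$-group. Let $M'\to M$ be the pullback along $\theta$. Then $X_{M'}\to X$ is a mod~$2$ homology equivalence, so $2$ acts invertibly on its fiber. Since $x_1$ is $2$-power torsion, it lifts to $\pi_0X_{M'}(1)$, and therefore to $\pi_0X_K(1)$ for some finite simplicial complex $K\to M'$. On $K$ we have $\theta=E-m$, where $E$ is a Euclidean bundle of rank $m$ and $E\otimes\C$ is a flat $O_m(\C)$-bundle.

\smallskip
\emph{Step 2: a smooth variety.} Place the vertices of $K$ at the basis vectors of a real affine space, and let $K^{\rm aff}$ be the union of the affine spans of its simplices. The inclusion $K\to K^{\rm aff}(\C)$ is a homotopy equivalence. On the Zariski cover by the nonvanishing loci of the coordinates, the constant transition functions of $E\otimes\C$ define an algebraic quadratic bundle on $K^{\rm aff}_\C$.

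Let $V$ run through the affine \'etale neighborhoods of $K^{\rm aff}$ in the affine space. These are smooth real varieties with $K\subset V(\R)$, and their limit is the henselization. By (D) and the comparison of \'etale and singular cohomology,
\begin{equation}\label{hensel}
\operatorname{colim}_VH^*(V(\C);\F)\cong H^*(K;\F).
\end{equation}
Projective modules and nondegenerate symmetric forms lift along a henselian pair. We may thus assume that the quadratic bundle extends over $V_\C$.

Let $U$ be the Weil restriction of $V_\C$ to $\R$, with its diagonal map $V\to U$. Weil restriction of the bundle, with the trace of its form, gives a quadratic bundle $\xi$ of rank $2m$ on $U$. We have $U(\C)=V(\C)\times V(\C)$ with the interchange action, and a map of pairs $(K\times K,K)\to(U(\C),V(\C))$. The pullback of $\xi$ is $(E\times E)\otimes\C$, with involution $(v,v')\mapsto(\overline{v'},\overline v)$.

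For a smooth $U$-scheme $Z$, let $S(\xi_Z)\to Z$ be the bundle of vectors on which the form takes the value $1$, and put
$$\mathcal L(Z)=\Sigma^{-2m,-m}\operatorname{cofiber}\bigl(S(\xi_Z)_+\to Z_+\bigr).$$
The same formula applies to the smooth variety $Z\times_UV$. Define
$$\mathcal X(Z)=\operatorname{cofiber}\bigl(\mathcal L(Z\times_UV)\to\mathcal L(Z)\bigr),$$
which is functorial in $Z$. The unit sphere of $E\times E$ includes in the complex unit quadric by an equivariant fiberwise equivalence. So there is a map $X_K\to\Rea\mathcal X(U)$. By~(\ref{hensel}), it induces an isomorphism in ordinary and Borel mod~$2$ cohomology after passing to the colimit over $V$. Induction on the filtration of $T$ shows that $X_K\to X\to T$ extends over $\Rea\mathcal X(U)$ for some $V$. Fix such a $V$.

\smallskip
\emph{Step 3: descent.} Let $P\to U$ be the smooth projective scheme of totally isotropic subbundles of rank $m$ in $\xi$. If $\xi_Z$ has such a subbundle $L$, then pairing with $L$ makes $S(\xi_Z)$ an affine bundle over the complement of the zero section in $L^\vee$. In that case $\mathcal L(Z)\simeq\Sigma^{-2m,-m}\Th(L^\vee)$. Thus, for a nonempty set $I\subset\{1,\ldots,R\}$, the fiber power $P^I$ over $U$ gives a spectrum $\mathcal X(P^I)$ of level at most $1$. For $0\leq j<R$, set
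$$\mathcal Y_j=\hocolim_{|I|\geq R-j}\mathcal X(P^I),$$
where the maps are projections. The nerve of the indexing poset has dimension $j$, so $\mathcal Y_j$ has level at most $j+1$. Apply Lemma~\ref{weights} to $\Rea\mathcal Y_{R-1}\to\Rea\mathcal X(U)\to T$.

Sending an isometry $\varphi$ to the graph of $\sqrt{-1}\,\varphi$ defines an equivariant map $Q\to P(\C)$ over $U(\C)$. Let $X_K(Q^I)$ be the Thom spectrum of $\theta\times\theta$ over the pair $(Q^I,Q^I|_K)$, with fiber powers taken over $K\times K$. We obtain a map of sequences, compatible with the maps to $T$:
\begin{equation}\label{seq}
X_j:=\hocolim_{|I|\geq R-j}X_K(Q^I)\longrightarrow\Rea\mathcal Y_j\longrightarrow Y_{-j-1}.
\end{equation}

\emph{Step 4: lifting the class.} Let $\mathcal A$ be the filtered parametrized spectrum with $\mathcal A_i=\Sph$ for $i\leq0$, $\mathcal A_1=Q_+$, and $\mathcal A_i=0$ for $i>1$. Filtration one of the smash product $\mathcal A\wedge\Hb^\bullet$ is the fiber of $\Sph\to(\Sph/Q_+)\wedge H$. By Lemma~\ref{section}, $a^\delta$ lifts to it over the $2n$-skeleton. Take the $R$-th smash power and use the pairing of Adams towers $\Hb^\bullet\wedge\Hb^\bullet\to\Hb^\bullet$~\cite[Chapter~IV]{BMMS}. This lifts $a^{\delta R}$, over the skeleton, to filtration $R$ of $\mathcal A^{\wedge R}\wedge\Hb^\bullet$.

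The lift of $x_1$ in $\pi_0X_K(1)$ comes from the $2n$-skeleton, by connectivity. We can therefore multiply it by the lift of $a^{\delta R}$. Filtration $i$ of $\mathcal A^{\wedge R}$ is $\hocolim_{|I|\geq i}Q^I_+$. After dividing by $\Hb^R$ the terms with $i\leq0$ disappear, and we obtain a class in
$$\pi_0\Bigl(\hocolim_{0\leq j'\leq j<R}X_{j'}\wedge\Hb^j/\Hb^R\Bigr)(c)$$
lying over the image of $x_c$. Its image under~(\ref{seq}) is the required class.
\end{proof}

\section{Binary expansions}\label{binary}

We now show that each binary digit raises the value of $f+j$. From here on $n$ is even and $N=n+2$.

Let $H_\star$ denote $RO(C_2)$-graded homology with constant coefficients $\F$, and let $u$ be the usual coefficient class of degree $1-\sigma$. We recall the following from~\cite[\S6]{HK}; see also~\cite[\S2]{LSWX}. The dual Steenrod algebra is free over the coefficients. It contains the Hopf algebra $\Xi=\F[\xi_1,\xi_2,\ldots]$, where $\xi_i$ has degree $(2^i-1)\rho$. The quotient by the $\xi_i$ is generated by primitive classes $\tau_i$ of degree $(2^i-1)\rho+1$, for $i\geq0$, with
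\begin{equation}\label{HuKriz}
\tau_i^2=a\tau_{i+1},\qquad\eta_R(u)=u+a\tau_0.
\end{equation}
The coefficients vanish in degrees $d\rho$ for $d\neq0$. Finally, $H_\star MU_\R$ is free on a $\Xi$-comodule concentrated in degrees $d\rho$ with $d\geq0$.

Consequently, for a pure tower, $H_\star G_f$ is free on a $\Xi$-comodule $D^f$ concentrated in degrees
\begin{equation}\label{degrees}
d\rho-f\quad\text{with}\quad d\geq f-1,
\end{equation}
and the connecting maps make $D^\bullet$ a complex of $\Xi$-comodules. Put $\Lambda=H_\star(EC_{2+})$. It has a basis of classes $a^{-\kappa}u^\ell$, for $\kappa\geq1$ and $\ell\in\Z$, of degree $\kappa\sigma+\ell(1-\sigma)-1$. The classes $a^{-\kappa}$ are primitive. By the Adams isomorphism, the groups
\begin{equation}\label{double}
C^{f,j}=\pi_*(G_f\wedge H\wedge\Hb^j)(c)
\end{equation}
form the double complex obtained by applying the normalized cobar complex to $\Lambda\otimes D^\bullet$. Here $\pi_0$ corresponds to the stem $n\rho-c\sigma$.

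For $\ell\neq0$ write $\ell^-=\ell-2^{\nu(\ell)}$, and set $\nu(0)=\infty$ and $0^-=-\infty$. Give a variable $v_i$ the weight $2^i-1$, and let $|\mu|$ be the weight of a monomial $\mu$.

\begin{lemma}\label{bars}
In the stem $n\rho-c\sigma$, the group $\Ext^j(\Lambda\otimes\Sigma^{d\rho-f}\Xi)$ has a basis indexed by the pairs $(\ell,\mu)$ such that $\mu$ is a product of $j$ variables $v_i$ with $i\geq\nu(\ell)$, and
$$\ell=n+1-(d-f)-|\mu|,\qquad2\ell^-<c+f+1<2\ell.$$
Multiplication by $a$ sends a basis element to the one with the same index if that exists, and to zero otherwise.
\end{lemma}
\begin{proof}
By change of rings, these are Ext groups of $\Lambda$ over the quotient in~(\ref{HuKriz}). This quotient is extended from an exterior coalgebra over $\F[a]$. So they are computed by the Koszul complex $\Lambda[v_0,v_1,\ldots]$, with differential $\sum v_iQ_i$, where $Q_i$ is dual to $\tau_i$ and $v_i$ has stem $(2^i-1)\rho$. From~(\ref{HuKriz}),
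$$Q_i(u^\ell)=\binom{\ell}{2^i}a^{2^{i+1}-1}u^{\ell-2^i}.$$
The binomial coefficient is the $i$-th $2$-adic digit of $\ell$.

Call $u^\ell\mu$ a source if $\ell\neq0$ and $\mu$ involves only variables of index at least $i=\nu(\ell)$. Its differential is $a^{2^{i+1}-1}$ times an element congruent modulo $a$ to $u^{\ell^-}v_i\mu$. Every monomial other than $1$ is either a source or arises in this way from exactly one source. A change of basis which is the identity modulo $a$ is invertible on our complex, since $a$ acts locally nilpotently. Thus the complex splits into two-term complexes and the span of the $a^{-\kappa}$. Its homology has as a basis the classes $a^{-\kappa}$, together with the classes $a^{-\kappa}u^\ell\mu$ for which $u^\ell\mu$ is a source and $1\leq\kappa<2^{\nu(\ell)+1}$. Comparing degrees gives the stated value of $\ell$, and $\kappa=2\ell-c-f-1$.
\end{proof}

Let $L$ be the sum of one or more of the largest binary digits of $N$, and put $h=\nu(L)$. As $N$ is even,
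\begin{equation}\label{digit}
h\geq1\quad\text{and}\quad L\leq N\leq L+2^h-2.
\end{equation}
For the next two propositions, fix an integer $k$ and set
$$c'=2(L-2^h)-k,\qquad c''=2L-k-1.$$
For a complex $D$ of $\Xi$-comodules, let $\mathbb H^k(D;c)$ be the cohomology of the total cobar complex of $\Lambda\otimes D$, in total degree $f+j=k$ and stem $n\rho-c\sigma$.

\begin{proposition}\label{algebra}
Suppose that $D$ satisfies~{\rm(\ref{degrees})} and that $D^f=0$ for $f<k-h$. Then $a^{c''-c'}\colon\mathbb H^k(D;c')\to\mathbb H^k(D;c'')$ is zero.
\end{proposition}
\begin{proof}
Replace $D$ by the total complex of its normalized cobar resolution over $\Xi$. This preserves both hypotheses, so we may assume that each $D^f$ is cofree. Lemma~\ref{bars} then applies, and~(\ref{degrees}) gives $\ell\leq N-|\mu|$ for all basis elements.

Suppose that a class stays nonzero from $c'$ to $c''$. Use the parameter $\gamma=c+k+1$, which runs from $2L-2^{h+1}+1$ to $2L$. For each $\gamma$, take the least $j$ such that the class has a representative supported in degrees $f\geq k-j$. This number lies between $0$ and $h$, and does not increase with $\gamma$. Let its successive values be $j_1>\cdots>j_p$, taken on intervals which start at $\gamma_1<\cdots<\gamma_p$.

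On the $i$-th interval, the leading term of a representative at $\gamma_i$ stays nonzero in $\Ext^{j_i}$. So Lemma~\ref{bars} gives a pair $(\ell_i,\mu_i)$ with
\begin{equation}\label{alive}
2\ell_i^-<\gamma-j_i<2\ell_i\quad\text{throughout the $i$-th interval.}
\end{equation}
If $L<\ell_i\leq N$, then $\ell_i^-\geq L$ by~(\ref{digit}), contradicting~(\ref{alive}). If $\ell_i=L$, then $|\mu_i|\leq2^h-2$ while each variable in $\mu_i$ has weight at least $2^h-1$, so $j_i=0$.

Write $\ell_i=L-m_i$. Taking $\gamma=2L$ in~(\ref{alive}) gives $j_p>2m_p$. Hence $m_p\geq1$ and $j_p\geq3$, and then $m_i\geq1$ for all $i$. We claim that
$$m_i\leq2^{j_i-3}.$$
For $i=p$ this follows from $j_p>2m_p$. Assume it for some $i$. Then $m_i<2^h$, so $2^{\nu(\ell_i)}\leq m_i$, and~(\ref{alive}) yields
\begin{equation}\label{birth}
\gamma_i\geq2L-4m_i+j_i+1.
\end{equation}
If $i>1$, then~(\ref{alive}) at $\gamma_i-1$ gives $\gamma_i\leq2L-2m_{i-1}+j_{i-1}$. With $\Delta=j_{i-1}-j_i\geq1$, we get
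$$m_{i-1}\leq2m_i+\tfrac12(\Delta-1)\leq2^\Delta m_i,$$
which proves the claim by descending induction. Now~(\ref{birth}) gives $\gamma_1>2L-2^{h-1}$, whereas $\gamma_1=2L-2^{h+1}+1$. This is a contradiction.
\end{proof}

Proposition~\ref{algebra} handles only small Adams filtrations. Larger ones will be dealt with by a vanishing line, so we set them aside. For an integer $A$, define
$$\Omega_k=\{(f,j):\ f+j\geq k\ \text{ or }\ f+2j\geq A\}.$$

\begin{proposition}\label{step}
Consider a pure tower, and assume that $J=A-k+1$ satisfies $2\leq J\leq\min(R,h+2)$. If $z\in\pi_0Y_R[\Omega_k](c')$, then the image of $a^{c''-c'}z$ in $\pi_0Y_R[\Omega_{k-1}](c'')$ lifts to $\pi_0Y_R[\Omega_{k+1}](c'')$.
\end{proposition}
\begin{proof}
Let $C_{<J}$ be the quotient of the double complex~(\ref{double}) in which $j<J$. Points of $\Omega_k$ with $f+j<k$ have $j\geq J$. So the image of $z$ in $Y_J[\Omega_k]$ determines a cocycle $(z^f)$ of total degree $k$ in $C_{<J}$.

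The set $\Omega_k\setminus\Omega_{k+1}$ is given by $f+j=k$ and $j<J-1$. The set $\Omega_{k-1}\setminus\Omega_k$ is given by $f+j=k-1$ and $j<J$. The connecting map between the corresponding quotients is the total differential. It is therefore enough to show that $a^{c''-c'}(z^f)$ is a coboundary in $C_{<J-1}$.

Put $e=k-J+2\geq k-h$, and let $\overline D$ be the complex
$$D^e/dD^{e-1}\longrightarrow D^{e+1}\longrightarrow D^{e+2}\longrightarrow\cdots.$$
The components $z^f$ with $f\geq e$ define a cocycle in the untruncated total complex for $\overline D$. By Proposition~\ref{algebra}, it becomes a coboundary after multiplication by $a^{c''-c'}$. Lift a bounding cochain to $D$ and subtract its coboundary. What remains in $C_{<J-1}$ is concentrated in bidegree $(e,J-2)$. Since the cobar terms are exact functors, it lies in the image of $C^{e-1,J-2}$. It is thus a coboundary in $C_{<J-1}$.
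\end{proof}

\section{Embedding dimension via Adams filtration}\label{final}

In this section spectra are localized at $2$. This loses nothing, since $x_c$ is $2$-power torsion for $c\geq1$. Let $\{\Sph_j\}$ be a minimal Adams tower for $\Sph$, with $\Sph_j=\Sph$ for $j\leq0$ and $\Sph_\infty=0$. It receives a map from the tower $\{\Hb^j\}$. For $j\geq0$ the spectrum $\Sph_j$ is connective and $\pi_0\Sph_j=2^j\Z_{(2)}$. Adams' vanishing theorem~\cite{Ad} gives
\begin{equation}\label{line}
\pi_i\Sph_j=0\quad\text{for $0<i<2j-3$.}
\end{equation}

\begin{lemma}\label{end}
Let $\{Y_f\}$ be a tower of $C_2$-spectra with colimit $Y$, in which $Y_f$ is $(f-2)$-connective. For $2\leq R\leq\infty$, put
$$F^R_k=\hocolim_{f+2j\geq k}Y_f\wedge\Sph_j/\Sph_R.$$
If $2n-c\leq k-7$, then $a$ annihilates the image of $\pi_0F^R_k(c)$ in $\pi_0(Y\wedge\Sph/\Sph_{R-1})(c)$.
\end{lemma}
\begin{proof}
We may let $j$ range over all integers. Define $B^R_k$ in the same way as $F_k^R$, with the Eilenberg--Mac\,Lane spectrum of $2^j\Z_{(2)}/2^R\Z_{(2)}$ in place of $\Sph_j/\Sph_R$. The denominator is zero if $R=\infty$. By~(\ref{line}), the fiber of the natural map $F^R_k\to B^R_k$ is $(k-5)$-connective. In particular
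$$\pi_0F^{R-1}_{k-2}(c+1)\longrightarrow\pi_0B^{R-1}_{k-2}(c+1)$$
is injective.

Division by $2$ gives an equivalence $B^R_k\simeq B^{R-1}_{k-2}$, under which the natural map $B^R_k\to B^{R-1}_{k-2}$ is multiplication by $2$. These spectra are modules over $H\Z$ with trivial action. On such modules $2a=0$, because $a$ acts through the twisted Euler class in $H^1(BC_2;\Z^\sigma)=\Z/2$. Hence $a$ annihilates the image of $\pi_0F^R_k(c)$ already in $\pi_0F^{R-1}_{k-2}(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $\alpha=\alpha(N)$. By Whitney's theorem we may assume $\alpha\geq12$. Then $n\geq2^\alpha$, so $\sqrt n\geq2\alpha+1$. Take
$$R=\alpha,\qquad A=\alpha-2,\qquad\delta=\lceil2\sqrt n\,\rceil,\qquad T=\tau_{\leq2n}(X/2^R),$$
and note that $\delta R\leq n$. Let $L_i$ be the sum of the $i$ largest binary digits of $N$, and put $c_i=2L_i-i+2$.

Consider the pure tower given by Theorem~\ref{approx}. We claim that, for $1\leq i\leq\alpha$, there is a class in $\pi_0Y_R[\Omega_{i-2}](c_i)$ with the same image as $x_{c_i}$ in $\pi_0(T\wedge\Sph/\Hb^R)(c_i)$. For $i=1$ this follows from Theorem~\ref{approx}, since $\delta R+1\leq c_1$. To pass from $i$ to $i+1$, apply Proposition~\ref{step} with $k=i-2$ and $L=L_{i+1}$. Here $c'=c_i$, $c''=c_{i+1}$ and $J=\alpha-i+1$. The even number $N-L$ has $\alpha-i-1$ binary digits, all smaller than $2^h$. So $h\geq\alpha-i$, and the hypothesis on $J$ holds. This proves the claim.

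We have $c_\alpha=2n-\alpha+6$ and $\Omega_{\alpha-2}=\{f+2j\geq\alpha-2\}$. Put $c=2n-\alpha+9$. By Lemma~\ref{end} with $k=\alpha-2$, the class $x_{c+1}$ maps to zero in $\pi_0(T\wedge\Sph/\Sph_{R-1})(c+1)$.

Multiplication by $2^R$ is null on $\Sph/\Sph_{R-1}$, and the fiber of $X/2^R\to T$ is $(2n+1)$-connective. Hence $x_{c+1}$ is already zero in $\pi_0(X\wedge\Sph/\Sph_{R-1})(c+1)$, and so it lifts to $\pi_0(X\wedge\Sph_{\alpha-1})(c+1)$. Apply Lemma~\ref{end} once more, now with $R=\infty$ and $k=2\alpha$, to the tower which equals $X$ for $f\leq2$ and zero for $f>2$. It gives $x_{c+2}=0$. By Proposition~\ref{haef}, $M$ embeds in $\R^{c+2}=\R^{2n-\alpha+11}$.
\end{proof}

\begin{corollary}\label{all}
Inequality~{\rm(\ref{general})} holds for all $n\geq1$. For $k\geq1$, the set of $n$ for which $\Emb(n)$ exceeds the conjectured value by more than $k+14$ has upper density at most $2^{1-k}$.
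\end{corollary}
\begin{proof}
Let $m=4\lceil n/4\rceil$. By~(\ref{four}) we may assume $n<m$. Taking products with a sphere gives $\Emb(n)\leq\Emb(m)\leq2m-\alpha(m)+10$. Now use $m\leq n+3$ and $\alpha(n)\leq\alpha(m-1)=\alpha(m)+\nu(m)-1$. The integers $n$ with $\nu(m)>k$ have density $2^{1-k}$.
\end{proof}

\begin{example}{\em
Let $n=2^{100}-4$, so that $\alpha(n)=98$. The classical results embed every closed $n$-manifold in $\R^{2n-1}$. Theorem~\ref{main} embeds every one in $\R^{2n-88}$, while a product of projective spaces fails to embed in $\R^{2n-98}$.
}\end{example}

\begin{remark}{\em
The digits of $n+2$, rather than those of $n$, appear in Theorem~\ref{main} because a pure tower may contain summands with $d=f-1$ or $d=f$. For this reason the estimate weakens just below a multiple of a large power of two, and it gives nothing new for $n=2^e-1$, $2^e-2$ or $2^e-3$. To reach~(\ref{conj}) by this method one would have to control those summands, and also remove the constant losses, notably those in Lemma~\ref{end}.
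}\end{remark}

\end{document}
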